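\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corox}[thmx]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cU}{\mathcal U}
\newcommand{\g}{\mathfrak g}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Win}{Win}

\title[Thin $3$-manifold groups in uniform lattices]{Zariski-dense hyperbolic $3$-manifold groups in uniform lattices of simple Lie groups}
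\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every uniform lattice of a non-compact simple linear Lie group of large enough dimension contains a \emph{thin} subgroup isomorphic to the fundamental group of a closed hyperbolic $3$-manifold. In particular, every closed real, complex or quaternionic hyperbolic manifold of large dimension receives a $\pi_1$-injective map from a closed hyperbolic $3$-manifold. The construction is probabilistic and makes no arithmetic assumption.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $G$ be a connected non-compact simple linear Lie group and $\Gamma<G$ a lattice. Recall that $\Gamma$ is \emph{uniform} when $\Gamma\backslash G$ is compact, and that the \emph{thin} subgroups of $\Gamma$ are its Zariski-dense subgroups of infinite index. One would like to know which groups occur as thin subgroups of a \emph{given} lattice. For surface groups there are two methods. The dynamical one is due to Kahn and Markovi\'c \cite{KM}. The arithmetic one starts from a Fuchsian sublattice and bends it, as Audibert does for split groups in \cite{Au1,Au2}. This paper treats the next dimension.

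\begin{thmx}\label{A}
There exists $n_0$ with the following property. If $G$ is a connected non-compact simple linear Lie group of dimension at least $n_0$, then every uniform lattice of $G$ contains a thin subgroup isomorphic to the fundamental group of a closed hyperbolic $3$-manifold.
\end{thmx}

Thus only finitely many simple Lie algebras are left out. The subgroups are Anosov, and the manifolds cover the reflection orbifold of the right-angled dodecahedron. We do not estimate $n_0$.

\begin{corox}\label{B}
Every closed real, complex or quaternionic hyperbolic manifold of large enough dimension receives a $\pi_1$-injective map from a closed hyperbolic $3$-manifold.
\end{corox}

Sun \cite[\S6]{Su} raised the question whether high-dimensional hyperbolic manifold groups always contain $3$-manifold subgroups, and whether \cite{KM} can be generalized to find them. Corollary~\ref{B} answers it for closed manifolds of large dimension.

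\begin{corox}\label{C}
Let $A$ be a central division algebra over $\mathbb Q$ of large enough degree $n$ which splits over $\R$. The norm one elements of any order of $A$ contain a closed hyperbolic $3$-manifold group which is Zariski-dense in $\SL(n,\R)$.
\end{corox}

When $n$ is prime, the proper connected $\mathbb Q$-subgroups of $\SL(1,A)$ are tori. There is then no sublattice to bend.

Let $W$ be the reflection group of the right-angled dodecahedron of $\HH^3$. A \emph{framed representation} is a triple $(\Delta,\rho,\varphi)$, where $\Delta<W$ is torsion-free of finite index, $\rho:\Delta\to G$ is a homomorphism, and $\varphi$ is a $\rho$-equivariant map from the vertices of the dodecahedral tiling to $G$. Its \emph{increments} are the elements $\varphi(u)^{-1}\varphi(w)$, for $u,w$ adjacent. Two framed representations, possibly of different groups $\Delta$, are \emph{$\cU$-close} if corresponding increments differ by elements of $\cU\subset G$. We deduce Theorem~\ref{A} from the next result. In it, \emph{$\theta$-small} means roughly that the increments act on the Lie algebra within $\theta$ of the identity (Definition~\ref{small}).

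\begin{thmx}\label{D}
There is an absolute constant $\theta_0>0$ with the following property. Let $\Gamma$ be a uniform lattice of a connected Lie group $G$, and let $(\Delta,\rho,\varphi)$ be $\theta_0$-small. If $(\Delta_1,\rho_1,\varphi_1)$ is close enough to $(\Delta,\rho,\varphi)$, then for every neighbourhood $\cU$ of $1$ it is $\cU$-close to a framed representation $(\Delta',\rho',\varphi')$ with $\rho'(\Delta')<\Gamma$.
\end{thmx}

It matters that $\theta_0$ does not depend on $G$. In large dimension $\HH^3$ can be folded along its walls until the increments are $\theta_0$-small, while the map remains a quasi-isometric embedding.

The model for Theorem~\ref{D} is Bowen's theorem for free groups \cite{Bo}, and we follow his strategy. He discretizes $\Gamma\backslash G$, obtains a subshift of finite type with an invariant measure, and finds a periodic point. As he points out, the last step fails in general already for surface groups. We show that it works over $W$ when the measure satisfies exact conditional independence relations, like those of Pickard's planar fields \cite{Pi}. We then construct a measure satisfying them. The periodic point is assembled one colour of walls at a time by solving gluing equations, an idea taken from Agol \cite{Ag}. The consistency argument of Lemma~\ref{subst} is akin to that of \cite{BGMT}.

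After \cite{KM}, surface subgroups of arbitrary uniform lattices were found by Hamenst\"adt \cite{Ham} and Kahn--Rao \cite{KR} in rank one, by Kahn--Labourie--Mozes \cite{KLM} in many groups of higher rank, and by Luo--Yu \cite{LY} in $\mathrm{PSL}(n,\R)$ for $n\geq4$. Thin hyperbolic manifold groups of dimension at least $3$ have been constructed in particular arithmetic lattices: see Ballas--Long \cite{BL}, Douba \cite{Do}, Audibert--Douba--Lee--Marquis \cite{ADLM} and Lee \cite{Le}. These constructions use a hyperbolic sublattice or an integral reflection representation, and do not apply to an arbitrary lattice.

\medskip\noindent\textbf{Organization of the paper.}
Section 1 introduces Pickard families. Section 2 shows that discrete Pickard families have periodic points. Section 3 gives a tool for prescribing marginals. We use it in Section 4 to construct a Pickard family on $\R$, and in Section 5 to carry this family to $\Gamma\backslash G$ and prove Theorem~\ref{D}. Section 6 proves Theorem~\ref{A}, of which the corollaries are special cases.

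\section{Background on the dodecahedral tiling}

\subsection{Tiles and walls}
The \emph{cells} of the tiling are its vertices, edges, faces and \emph{tiles}. When a cell indexes coordinates, we identify it with its set of vertices. The \emph{walls} are the mirrors of the reflections of $W$. Each has one of twelve \emph{colours}, given by the conjugacy class of its reflection. Distinct walls of one colour are at distance at least some $c_0\in(0,1)$. We use two standard facts \cite{Sc,ALR,Hag}.
\begin{itemize}
\item[(F1)] Let $C\subset\HH^3$ be convex, and let $N_r(C)$ be the smallest convex union of tiles containing the tiles that meet the $r$-neighbourhood of $C$. Then $N_r(C)$ lies in the $(r+c)$-neighbourhood of $C$, for an absolute constant $c$. A convex union of tiles contains the minimal galleries between its tiles.
\item[(F2)] Convex cocompact subgroups of $W$ are separable.
\end{itemize}

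\subsection{Subgraphs of a tile}\label{names}
Fix a vertex $v$ of a tile and let $\{i,j,l\}=\{1,2,3\}$. The vertices at distance $1,2,3,4,5$ from $v$ are denoted $a_i,b_{ij},c_{ij},d_i,s$, in such a way that the edges are
\[va_i,\quad a_ib_{ij},\quad b_{ij}b_{ji},\quad b_{ij}c_{ij},\quad c_{ij}c_{il},\quad c_{ij}d_l,\quad d_is.\]
The antipodal pairs are $(v,s)$, $(a_i,d_i)$ and $(b_{lj},c_{ij})$. Let $U_v=\{v,a_i,b_{ij}\}$ be the union of the three faces at $v$. It contains no antipodal pair. A \emph{corner} is a union of two adjacent edges of a face.

For a tile $T$, let $\cK(T)$ consist of the sets $U_v$, the unions of two adjacent faces, the faces with one pendant edge, the faces, and the following trees: vertices, edges, corners, tripods, and paths of three edges not lying in a face. For a face or an edge $c\subset T$, let $\cK(c)$ consist of the members strictly contained in $c$.

\begin{lemma}\label{graph}
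\begin{enumerate}
\item The family $\cK(c)$ is closed under non-empty intersections.
\item If $K\in\cK(c)$ is not a cell, it has a vertex $p$ such that every member strictly inside $K$ lies in a member strictly inside $K$ which contains $p$.
\item Let $L\geq1$ and $K\in\cK(c)$. A function $K\to[-L,L]$ which varies by at most $1$ along edges extends to $c$, with variation at most $9/10$ along the other edges and absolute value at most $L-1/2$ at the other vertices.
\end{enumerate}
\end{lemma}

\begin{proof}
From the list of edges, $U_v$ is convex, meaning that it contains all shortest paths between its vertices. For $v,v'$ at distance $1,2,3,4$, the set $U_v\cap U_{v'}$ is respectively two adjacent faces, a face with a pendant edge, a path of three edges, and an edge. It always lies in two of the faces at $v$. The convex subsets of a face with a pendant edge are exactly the members it contains. Hence all members are convex and (1) holds.

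For (2), take $p=v$ in $U_v$, the attaching vertex in a face with a pendant edge, and a vertex which is not a leaf in a tree. In $F\cup F'$ take $p\in F\cap F'$. Indeed, a proper convex subset of $F\cup F'$ misses one of the two vertices opposite to $F\cap F'$, so it lies in $F$ or $F'$ with a pendant edge.

For (3), give length $9/10$ to the other edges. By convexity, distances in $K$ do not change. Extend to a $1$-Lipschitz function and truncate the new values.
\end{proof}

\subsection{Pickard families}
Suppose that every vertex $u$ carries a measure space $Y_u$. The \emph{marginal} on $B\subset A$ of a function on $\prod_{u\in A}Y_u$ is its integral over the other variables.

\begin{definition}
A \emph{Pickard family} consists of functions $p_c\geq0$ on $\prod_{u\in c}Y_u$, one for each cell. They equal $1$ for vertices, $p_c$ has marginal $p_{c'}$ on each cell $c'\subset c$, and:
\begin{itemize}
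\item[(P1)] for a face $F$, the marginal of $p_F$ on a corner $e\cup e'$ is $p_ep_{e'}$;
\item[(P2)] for a tile $T$, the marginal of $p_T$ on $U_v$ is $\prod_{v\in F\subset T}p_F\big/\prod_{v\in e\subset T}p_e$, where $0/0=0$.
\end{itemize}
\end{definition}

Suppose that the family is only given on the boundary of $c$. The functions prescribed by (P1) or (P2) then have the following marginals $p_K$ on the smaller members of $\cK(c)$:
\begin{equation}\label{cons}
p_{F\cup F'}=p_Fp_{F'}/p_{F\cap F'},\qquad p_{F\cup e}=p_Fp_e,\qquad p_K=\prod_{e\subset K}p_e\quad\text{for a tree }K.
\end{equation}
These depend only on $K$. So the prescriptions agree with each other.

\section{Periodic points}

\begin{theorem}\label{periodic}
Let a group $\Gamma$ act freely with finitely many orbits on a countable set $Y$, preserving a measure which gives finite positive mass to each point. Let $\Delta<W$ be torsion-free of finite index. Let $(p_c)$ be a Pickard family with $Y_u=Y$, invariant under $\Gamma$ and $\Delta$, whose supports are finite modulo $\Gamma$. Then there are a finite index subgroup $\Delta'<\Delta$, a homomorphism $\rho':\Delta'\to\Gamma$ and a $\rho'$-equivariant map $y$ from the vertices to $Y$ such that $p_c(y|_c)>0$ for all $c$.
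\end{theorem}

\subsection{The random labelling}
A \emph{label} of a cell $c$ is a $\Gamma$-orbit in the support of $p_c$. After normalization, $p_c$ gives a probability $\mu_c$ on the labels. A labelling of tiles is \emph{admissible} if adjacent tiles induce the same label on their common face. Since $\Gamma$ acts freely and $\HH^3$ is simply connected, an admissible labelling of all tiles comes from a map $y$, unique up to $\Gamma$. So it suffices to find an admissible labelling with finite $\Delta$-orbit.

For each $o\in\HH^3$ choose a tile containing it. A set $A$ of tiles is \emph{star-shaped about $o$} if it contains the minimal galleries from this tile to its members. For $A$ finite and star-shaped, give an admissible labelling $\omega$ of $A$ the mass
\[\prod_c\mu_c(\omega_c)^{(-1)^{\operatorname{codim}c}},\]
where $c$ runs over the cells all of whose surrounding tiles are in $A$. Add the tiles in order of gallery distance from $o$. The faces of a new tile $T$ which lead towards $o$ have a common cell. By (P2) and \eqref{cons}, the new factors are the conditional probability under $\mu_T$ of the label of $T$, given the labels of these faces. So the masses define a probability $\mu$ on labellings of all tiles.

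Finite convex sets are star-shaped about each of their interior points. Hence $\mu$ does not depend on $o$, and it is $\Delta$-invariant. The sequential description shows that two sets $A,B$ which are star-shaped about $o$ have independent labels given those of $A\cap B$. We write this as $A\perp B\mid A\cap B$.

\subsection{Systems}
We will make the labels periodic along some convex sets, and record the periodic pattern as a new label. Here is the bookkeeping. Convex sets are closed, and $\pi_C$ denotes the nearest point projection to $C$.

A \emph{system} is a sequence $\cO_1,\dots,\cO_k$, $k\leq12$, of families of convex sets, called \emph{objects}. The members of one family lie in distinct walls of one colour. Each family has a \emph{radius} $D_i\geq10D_{i-1}$, where $D_0$ is a large absolute constant, and a \emph{precision} $R_i$. We call $D$ \emph{large} if $D\geq10D_k$. The \emph{variables} are the tiles and the objects. For $C$ convex, define recursively
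\[S_D(C)=N_{2D}(C)\cup\bigcup_{d(O,C)\leq D}\big(\{O\}\cup S(O)\big).\]
For $O\in\cO_i$ and $o\in\HH^3$ we put
\[S(O)=S_{D_i}(O),\qquad \Win_o(O)=S(O)\cap S_{R_i}(\pi_Oo),\]
both computed with the families before $\cO_i$ only. A set of variables is \emph{bounded} if it lies in some $S_D(C)$ with $C$ bounded. Finally let
\[S_D(o,C)=S_D(C)\cup S_{3D}([o,\pi_Co]).\]

A set $A$ of variables is \emph{$o$-closed} if its tiles are star-shaped about $o$, if $S(O)\subset A$ for each object $O\in A$, and if $A\cap S(O)\subset\Win_o(O)$ for each object $O\notin A$. Unions and intersections of $o$-closed sets are $o$-closed.

\begin{lemma}\label{chain}
There is an increasing function $f$ with the following property. Let $D$ be large. Let $O$ be an object, or a convex set regarded as belonging to a new last family of radius $D$. Suppose that its precision is $R\geq f(D)$. Let $A$ be $S_D(C)$ or $S_{3D}([o,\pi_Co])$, and suppose that $A\cap S(O)\not\subset\Win_o(O)$. Then some $q\in O$ with $d(\pi_Oo,q)\geq R/100$ is at distance less than $c_0$ either from $C\cup[o,\pi_Co]$ or from an object of $A$ whose family is not earlier than that of $O$.
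\end{lemma}

\begin{proof}
Let $z=\pi_Oo$ and $y\in A\cap S(O)\setminus\Win_o(O)$. Pick a point $p$ of $y$. Below, $K$ denotes constants depending only on $D$.

The relation $y\in S(O)$ comes from a chain $O,O_1,\dots,O_m=y$ of bounded length, with consecutive terms at most $3D$ apart. As $y$ is not in the window, all $O_i$ are at distance more than $R$ from $z$. Take $q_0\in O$ within $3D$ of $O_1$. Two points of a convex set at distance $R$ from $z$ have Gromov product at $z$ at least $R-K$. Hence $(p\cdot q_0)_z\geq R-K$. On the other hand $(o\cdot q_0)_z$ is bounded. So the first $R/2$ units of $[z,q_0]$ stay within $K$ of $[o,p]$.

The relation $y\in A$ gives a second chain from $o$ to $y$, of at most $16$ convex sets. It consists of $[o,\pi_Co]$, possibly $C$, and variables of $A$. The segment $[o,p]$ stays within $K$ of their union. Consider the part of $[z,q_0]$ between distances $R/100$ and $R/2$ from $z$. Some subsegment of length $R/40$ stays within $K$ of a single member of the chain. For $R$ large its midpoint $q$ is at distance less than $c_0$ from that member. This member is neither a tile nor an object earlier than $O$, since otherwise $y\in S_R(z)$.
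\end{proof}

\begin{lemma}\label{closed}
Let $D$ be large and all precisions at least $f(D)$. Then $S_D(o,C)$ is $o$-closed. If $o\in C$, so is $S_D(C)$.
\end{lemma}

\begin{proof}
The condition on objects of the set holds by definition. If the condition on windows fails for $O$, Lemma~\ref{chain} applies, and each of its alternatives puts $O$ in the set.

We claim that minimal galleries from $o$ to tiles of $S_D(C)$ stay in $S_D(C)$ or within $3D$ of $[o,\pi_Co]$, and stay in $S_D(C)$ if $o\in C$. This implies star-shapedness. We use induction on the number of families.

First let the gallery end in $N_{2D}(C)$. A tile of the gallery outside $N_{2D}(C)$ lies, together with $o$, in a half-space at distance at least $2D$ from $C$. So $o\notin C$, and the tile projects to $C$ at bounded distance from $\pi_Co$. By (F1) it is at bounded distance from $[o,\pi_Co]\cup N_{2D}(C)$. The claim follows in this case.

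Now let the gallery end in $S(O)$, where $O\in\cO_i$ and $d(O,C)\leq D$. By induction it stays in $S(O)$ or within $3D_i$ of $[o,\pi_Oo]$. This segment is at bounded distance from the union of $[o,\pi_Co]$ and the $D$-neighbourhood of $C$. As $D\geq10D_i$, the claim follows.
\end{proof}

Each object $O$ will have finitely many \emph{labels}, which are labellings of $S(O)$. Admissibility now also requires the label of $O$ to agree with the labels on $S(O)$. Bounded sets take finitely many values under admissible labellings. A \emph{field} is a probability on admissible labellings of all variables such that, for every $o$:
\begin{itemize}
\item[(a)] $A\perp B\mid A\cap B$ for all $o$-closed $A,B$;
\item[(b)] every admissible labelling of a bounded $o$-closed set has positive probability.
\end{itemize}
The measure $\mu$ above is a field on the empty system.

\subsection{Adding a family}

\begin{lemma}\label{subst}
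Let $\mu$ be a field, invariant under a group $\Lambda<\Delta$ which preserves the system. Let $\cO$ be a new $\Lambda$-invariant family, of large radius $D$ and precision $R$. Suppose that all precisions, including $R$, are at least $f(10D)$. For $O\in\cO$ let $\nu_O$ be a finitely supported probability on admissible labellings of $S(O)$, depending equivariantly on $O$, which agrees with $\mu$ on every window $\Win_o(O)$.

Then the enlarged system has a $\Lambda$-invariant field $\mu'$ under which the label of $O$ has law $\nu_O$. It agrees with $\mu$ on the old set $S_D(z)$, for every $z\in\HH^3$.
\end{lemma}

\begin{proof}
The labels of $O$ are the points of the support of $\nu_O$. Until the last step, all sets are taken in the old system. Fix $o$ and write $T_O=S_D(o,O)$.

\emph{Step 1: if $X$ is $o$-closed and $\Win_o(O)\cup(X\cap S(O))\subset V\subset S(O)$, then $X\perp S(O)\mid V$.}
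Let $z=\pi_Oo$ and $E=S_{3D}([o,z])$. By Lemma~\ref{chain}, $E\cap S(O)\subset V$. Both $E$ and $S(O)$ are $z$-closed, so $E\perp S(O)\mid V$. Both $X\cup E$ and $T_O=S(O)\cup E$ are $o$-closed, so $X\perp S(O)\mid E\cup V$. The two relations give the claim.

Lemma~\ref{chain} also shows that, for distinct $O,O'\in\cO$,
\begin{equation}\label{leaf}
d(o,O')\leq d(o,O)\ \Longrightarrow\ T_{O'}\cap S(O)\subset\Win_o(O).
\end{equation}
Indeed, the point $q$ of the lemma is much farther from $o$ than $\pi_{O'}o$ is, and $d(O,O')\geq c_0$. Applying the lemma with a larger $R$ shows that $T_{O'}\cap S(O)$ is bounded in all cases.

\emph{Step 2: densities.} For $V\subset S(O)$ bounded and $x$ a label of $O$, put
\[h_O^V(x,\omega)=\nu_O(x)\,\mathbf 1[x|_V=\omega|_V]\big/\mu(\omega|_V).\]
By (b), $x|_V$ has positive probability. So $\mathbb E[h_O^{V'}\mid V]=h_O^V$ for $V\subset V'$. By hypothesis $\sum_xh_O^V=1$ when $V=\Win_o(O)$. Let $\cF\subset\cO$ be finite, and let $Z$ be bounded, $o$-closed, and contain the windows of the members of $\cF$. On labellings of $Z\cup\cF$ define
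\[m_{Z,\cF}=\mu|_Z\cdot\prod_{O\in\cF}h_O^{Z\cap S(O)}.\]
These measures have two properties.

(i) \emph{If $Z$ contains $T_{O'}\cap S(O)$ for all distinct $O,O'\in\cF$, and $Z\subset Z'$, then $m_{Z,\cF}$ is a marginal of $m_{Z',\cF}$.} Treat the factors one at a time, using Step 1 with $X=Z\cup\bigcup_{O'\neq O}T_{O'}$ and $V=Z\cap S(O)$.

(ii) \emph{Let $\cF'\subset\cF$. Let $X$ be $o$-closed, with $S(O)\subset X$ for $O\in\cF'$ and $X\cap S(O)\subset\Win_o(O)$ for $O\in\cF\setminus\cF'$. Then $m_{X\cap Z,\cF'}$ is a marginal of $m_{Z,\cF}$.} Take $O\in\cF\setminus\cF'$ farthest from $o$. Add to $X$ the sets $T_{O'}$ for the other $O'\in\cF\setminus\cF'$. By \eqref{leaf}, Step 1 applies to this union with $V=\Win_o(O)$. So the factor of $O$ integrates to $1$. Repeat.

\emph{Step 3: the limit.} Let $B$ be a ball containing $o$, and let $\cF_r$ be the set of $O\in\cO$ within $r$ of $o$. For $r$ large, Lemma~\ref{chain} and \eqref{leaf} show that (ii) applies to $\cF'=\cF_r$ and $X=S_D(B)\cup\bigcup_{O\in\cF_r}T_O$. Together with (i), this shows that the marginal of $m_{Z,\cF}$ on any finite set of variables becomes constant as first $Z$ and then $\cF$ increase. The total mass is $1$, by (ii) with $\cF'=\emptyset$. The limit $\mu'$ is a probability on admissible labellings.

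One can compute $\mu'$ with $Z=S_D(B)$ for large balls $B$, and these sets are closed for every point of $B$. So $\mu'$ does not depend on $o$, and it is $\Lambda$-invariant. The two assertions on marginals follow from (ii), first with $o\in O$ and $X=S(O)$, then with $o=z$ and $X=S_D(z)$.

\emph{Step 4: $\mu'$ is a field.} Let $A,B$ be bounded and $o$-closed in the enlarged system. Write $A\cup B=X\cup\cF'$, where $X$ consists of the old variables. By (i) and (ii), the law of $(X\cap Z)\cup\cF'$ is $m_{X\cap Z,\cF'}$ for $Z$ large. This gives (b). Each factor $h_O$ depends only on variables of $A$ or only on variables of $B$, so it preserves the conditional independence given by (a) for $\mu$. Letting $Z$ increase gives (a). For unbounded $A,B$, intersect with $S_{10D}$ of large balls and use martingale convergence.
\end{proof}

\subsection{Proof of Theorem~\ref{periodic}}
We call $\HH^3$ the \emph{piece of level $12$}. Let $Q$ be a piece of level $j\geq1$. The walls of colour $j$ which cross $Q$ meet it along \emph{cuts} and divide it into \emph{parts}. Cuts and parts are pieces of level $j-1$. They are the edges and vertices of a tree. Each piece is convex, and is a translate of the orbit of a cell under a standard subgroup of $W$. So its stabilizer acts on it cocompactly. Pieces of level $0$ are cells. The theorem is the case $j=12$ of the next statement.

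\begin{proposition}
For all $j$ and $D$ there is $R(j,D)$ with the following property. Let $\Lambda<\Delta$ act cocompactly on a piece $Q$ of level $j$. Let $\mu$ be a $\Lambda$-invariant field on a $\Lambda$-invariant system with at most $12-j$ families. Suppose that $D$ is large and that all precisions are at least $R(j,D)$. Then there is a finitely supported $\Lambda$-invariant probability on admissible labellings of $S_D(Q)$ which agrees with $\mu$ on $S_D(z)$ for all $z\in Q$.
\end{proposition}

\begin{proof}
For $j=0$ take the law of $S_D(Q)$. Let $j\geq1$. For $D'\geq2D$ large enough in terms of $D$, the following holds.
\begin{itemize}
\item[$(*)$] Let $Q',Q''$ be parts. Let $y'\in S_{2D}(Q')$ and $y''\in S_{2D}(Q'')$ be equal, or be adjacent tiles. Then there is a part $Q^*$ such that $y'\in S_{D'}(O)$ for each cut $O$ between $Q'$ and $Q^*$, and $y''\in S_{D'}(O)$ for each cut between $Q^*$ and $Q''$.
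\end{itemize}
Indeed, consider the chain from a point of $Q'$ to $y'$ and the chain from a point of $Q''$ to $y''$. Each chain, and their union, is quasi-convex with constants depending on $D$. So the geodesic between the two points, which lies in $Q$, stays close first to one chain and then to the other. Take $Q^*$ containing the transition point.

Put $R=\max\{D',f(10D'),R(j-1,10D')\}$ and $R(j,D)=\max\{R,R(j-1,R)\}$. Apply the induction hypothesis with parameter $R$ to one cut $O$ in each orbit, and restrict the result to $S_{D'}(O)$. This gives measures $\nu_O$ as in Lemma~\ref{subst}. Add the cuts as a family of radius $D'$ and precision $R$. Apply the induction hypothesis to $\mu'$ and to one part $Q'$ in each orbit, with parameter $10D'$. We get an equivariant collection of measures $\nu_{Q'}$. Under $\nu_{Q'}$, each cut $O$ bounding $Q'$ has a label of law $\nu_O$.

By (F2) there is a normal subgroup $\Lambda'<\Lambda$ of finite index, acting on the tree without inversions, whose stabilizer of each $Q'$ fixes the support of $\nu_{Q'}$ pointwise. The quotient of the tree by $\Lambda'$ is a finite graph. Its vertices and edges carry finite probability spaces, and each vertex space maps onto the adjacent edge spaces, preserving the measure.

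Suppose that the weights are rational with denominator $n$. Take $n$ copies of each vertex, labelled in the given proportions. Over each edge, match copies which induce the same label. This is an $n$-sheeted cover of the graph. The $n$ lifts of the tree form a finite $\Lambda'$-invariant collection of compatible labellings of the parts, distributed as $\nu_{Q'}$ on $Q'$. In general the weights are a non-negative solution of a rational linear system, hence a convex combination of rational solutions. Take the same combination, and average over $\Lambda/\Lambda'$.

The old set $S_D(Q)$ is covered by the old sets $S_{2D}(Q')$. By $(*)$, compatible labellings of the parts define an admissible labelling of it. For $z\in Q'$, the law of $S_D(z)$ is the same under $\nu_{Q'}$, $\mu'$ and $\mu$.
\end{proof}

\section{Generalities on marginals}

Let $\cK$ be a family of subsets of $\{1,\dots,n\}$. Functions $\delta_K$ on $\R^K$, $K\in\cK$, are \emph{consistent} if their marginals agree on intersections. For an empty intersection this means equal integrals.

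Fix finitely many \emph{constraints} $e$. Each is a polyhedral seminorm $\|\cdot\|_e$ on a set of coordinates $J_e$, and is \emph{inside} $K$ if $J_e\subset K$. We assume that the constraints inside $K$ cut out a bounded subset of $\R^K$, for $K\in\cK$ and for $K=\{1,\dots,n\}$. Given $t>0$, consider Borel sets
\begin{equation}\label{sandwich}
\{\|x\|_e<1-t\}\subset\mathcal A_e\subset\{\|x\|_e<1\}
\end{equation}
in $\R^{J_e}$. A point of $\R^K$ is \emph{allowed} if it lies in $\mathcal A_e$ for all $e$ inside $K$.

Given a collection of half-spaces, consider finite sums of products of a compactly supported continuous function with indicators of these half-spaces. A function is \emph{tame} if it is a uniform limit of such sums, with supports in a fixed compact set.

Let $I_j$ be finitely many smooth strongly convex functions on $\R^n$, and $a_j\geq0$ bounded continuous functions. For $A\subset K\in\cK$ and $x\in\R^A$, let $E_j(x)$ be the minimizer of $I_j$ in the fibre over $x$. Assume:
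\begin{itemize}
\item[(H1)] the minimum $I_A(x)$ does not depend on $j$, and $a_j(E_j(x))>0$ for some $j$;
\item[(H2)] if $K\in\cK$, if $x\in\R^K$ has $\|x\|_e\leq1$ for all $e$ inside $K$, and if $E_j(x)\in\operatorname{supp}a_j$, then $\|E_j(x)\|_e<1$ for all other $e$.
\end{itemize}
Put $m=\hbar^{-n/2}\sum_ja_je^{-I_j/\hbar}$, and denote its marginals by $m_K$.

\begin{lemma}\label{weighted}
There are $t,C>0$ such that the following holds for all small $\hbar>0$ and all sets \eqref{sandwich}. Every consistent family supported on allowed points, with $|\delta_K|\leq m_K$, is the family of marginals of a function $\eta$ supported on allowed points, with $|\eta|\leq Cm$. The function $\eta$ depends linearly on the family, and measurably on any parameters. If the $\delta_K$ are tame and the $\mathcal A_e$ are finite intersections of the given half-spaces, then $\eta$ is tame.

The same holds for even functions on the spaces $\R^K/\R(1,\dots,1)$, when $m$ is even and boundedness and strong convexity are understood modulo $(1,\dots,1)$.
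\end{lemma}

\begin{proof}
Put $w_A=\hbar^{-|A|/2}e^{-I_A/\hbar}$. By (H1) and Laplace's method, $m_A$ and $w_A$ are comparable on compact sets, uniformly in $\hbar$.

First let $\delta$ be a function on $\R^A$, supported in a fixed ball, with $|\delta|\leq w_A$ and with zero marginals on all proper subsets. For $B\subset A$, let $\delta^B$ be its primitive taken once in each variable of $B$. Each primitive can be computed from either end of the line, so $\delta^B$ is supported in the ball. Integrate on the side where the strongly convex function $I_A$ increases. This gives $|\delta^B|\leq C\hbar^{|B|/2}w_A$.

For $x$ in the ball, there is a smooth probability density $\kappa(x,\cdot)$ in the other variables such that
\[|\partial_B\kappa|\,w_A\leq C\hbar^{-|B|/2}m\qquad(B\subset A),\]
where $\partial_B=\prod_{u\in B}\partial_u$. Indeed, on a ball of radius $\sqrt\hbar$ around $x$, take a bump of width $\sqrt\hbar$ centred at $E_j(x)$, with $j$ given by (H1). Then glue with a partition of unity at scale $\sqrt\hbar$. The function $\partial_A(\delta^A\kappa)$ is bounded by $Cm$. Its marginal on $A$ is $\delta$, and its marginal on any set not containing $A$ is zero.

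Go through the subsets $A$ of the members of $\cK$ in order of size, and apply this construction to the remaining error on $A$. The supports stay in a compact set independent of $\hbar$. We obtain $\eta_0$ with the required marginals and $|\eta_0|\leq Cm$.

Now multiply $\eta_0$ by the indicator of the allowed points. By (H2) and compactness, for $t$ small, the non-allowed points above an allowed $x\in\R^K$ have $m$-mass at most $e^{-c/\hbar}m_K(x)$, for some $c>0$. So the new error is consistent, is supported on allowed points, and is at most $m_K/2$ for $\hbar$ small. Iterate and sum. Tameness is preserved by each operation, because integration over an interval whose endpoints vary continuously preserves continuity.

Modulo $(1,\dots,1)$, the sets with $|A|\leq1$ count as a single case. For $|A|\geq3$ the coordinate directions are pairwise independent in the quotient, and the argument is unchanged. For $|A|=2$, $\delta$ is an even function of one variable with integral zero. So it has a compactly supported second primitive, with the same bounds. Symmetrize at each step to keep the functions even.
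\end{proof}

We say that $\cK$ has the \emph{extension property} if there is $t_0>0$ such that, for $K\in\cK$, every $x\in\R^K$ with $\|x\|_e\leq1$ for $e$ inside $K$ has an extension with $\|x\|_e\leq1-t_0$ for the other $e$. This survives small perturbations of the constraints, as one sees by first shrinking $x$ slightly.

\begin{corollary}\label{crude}
If $\cK$ has the extension property, the first part of Lemma~\ref{weighted} holds with the bounds $|\delta_K|\leq1$ and $|\eta|\leq C$.
\end{corollary}

\begin{proof}
Take $a=1$ and $I=\sum\ell^{2r}+\varepsilon|x|^2$, where $\ell$ runs over the linear forms defining the constraints. For $r$ large and $\varepsilon$ small, comparison with the given extension proves (H2). Fix a small $\hbar$.
\end{proof}

\section{A Pickard family on the real line}

For a cell $c$, let $\Omega_c\subset\R^c$ be the set of functions which vary by less than $1$ along each edge.

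\begin{proposition}\label{scalar}
There is a $W$-invariant Pickard family $(q_c)$ with $Y_u=\R$, even and invariant under translations, such that $q_c$ vanishes outside $\Omega_c$ and is the restriction to $\Omega_c$ of a positive continuous function on $\overline{\Omega_c}$.
\end{proposition}

We start from a Gaussian family. It cannot simply be truncated, because conditional means may leave $\Omega_c$. Most of this section deals with that problem.

Let $H_A=\{k\in\R^A:\sum k_u=0\}$, the dual of $\R^A/\R(1,\dots,1)$. Let $\Phi$ be a smooth function on $H_A$ with Hessian bounded above and below by positive constants, and let $I$ be its Legendre transform. For $B\subset A$, the Legendre transform of $\Phi|_{H_B}$ is the fibrewise minimum of $I$. The minimizers are the points $\nabla\Phi(k)$, $k\in H_B$.

\subsection{The Gaussian family}
Let $(\psi_0,\dots,\psi_5)=(0,1,2,3,\frac72,\frac{15}4)$. For a tile $T$ define on $H_T$
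\[\Phi^0(k)=-\tfrac14\sum_{u,w}\psi_{d(u,w)}k_uk_w.\]
On $H_T$, the five distance matrices of the dodecahedral graph have the joint eigenvalues
\[(\pm\sqrt5,2,-2,\mp\sqrt5,-1),\quad(1,-2,-2,1,1),\quad(0,-3,3,0,-1),\quad(-2,1,1,-2,1).\]
So the Hessian of $\Phi^0$ has eigenvalues $(23\pm10\sqrt5)/8$, $7/8$, $3/8$ and $1/8$. All exceed $1/20$. Thus there is a non-degenerate Gaussian $x$, defined modulo constants, with $\mathbb E(x_u-x_w)^2=\psi_{d(u,w)}$. Adjacent edges have independent increments, since $\psi_2=2$.

Use the notation of \S\ref{names}, with $x_v=0$. Write
\[x_{a_i}=\alpha_i,\qquad x_{b_{ij}}=\alpha_i+\tfrac12\alpha_j+\iota_{ij}.\]
From the values of $\psi$, the three $\alpha_i$ and the three pairs $(\iota_{ij},\iota_{ji})$ are independent. The $\alpha_i$ have variance $1$, and each pair has variances $3/4$ and covariance $1/2$. This is (P2). Computing covariances, we find the conditional means given $U_v$:
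\begin{align*}
x_{c_{12}}&=\alpha_1+\tfrac12\alpha_2+\tfrac14\alpha_3+\iota_{12}+\tfrac12\iota_{13}+\tfrac1{10}(\iota_{23}+\iota_{32}),\\
x_{d_3}&=\tfrac34(\alpha_1+\alpha_2)+\tfrac38\alpha_3+\tfrac12(\iota_{12}+\iota_{21})+\tfrac7{20}(\iota_{13}+\iota_{23})+\tfrac1{10}(\iota_{31}+\iota_{32}),\\
x_s&=\tfrac58\textstyle\sum\alpha_i+\tfrac7{20}\sum\iota_{ij}.
\end{align*}
These formulas describe $x=\nabla\Phi^0(k)$ for $k\in H_{U_v}$. In the same coordinates,
\[k_{a_3}=\alpha_3-\tfrac85(\iota_{31}+\iota_{32})+\tfrac25(\iota_{13}+\iota_{23}).\]

\begin{lemma}\label{gauss}
Let $k\in H_{U_v}$ be such that $x=\nabla\Phi^0(k)$ is $1$-Lipschitz on $U_v$. There are $\tau_i\in[-\frac1{20},\frac1{20}]$ such that the gradient at $k$ of $\Phi^0+\sum\tau_ik_{a_i}k_{d_i}$ varies by less than $1$ along every edge not in $U_v$, except possibly the three edges $c_{ij}c_{il}$. On these,
\begin{equation}\label{marginal}
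x_{c_{ij}}-x_{c_{il}}=\tfrac12(x_{b_{ij}}-x_{b_{il}}).
\end{equation}
\end{lemma}

\begin{proof}
The increments on $U_v$ are $\alpha_i$, $\beta_{ij}=x_{b_{ij}}-x_{a_i}$ and $\gamma_{ij}=x_{b_{ij}}-x_{b_{ji}}$. They lie in $[-1,1]$. Put $X=x_{d_3}-x_{c_{12}}$ and $Y=x_s-x_{d_3}$. Substitution gives \eqref{marginal} and the following identities, where $\sum'$ adds the term with $1$ and $2$ exchanged:
\begin{align*}
20(x_{c_{12}}-x_{b_{12}})&=10\beta_{13}+2\beta_{23}+2\beta_{32}-\alpha_2-\alpha_3,\\
40X&=20\gamma_{21}+10\beta_{23}+3\gamma_{31}-3\beta_{13}+\beta_{31}+\alpha_1,\\
40Y&=\textstyle\sum'(5\beta_{31}+5\gamma_{31}+5\beta_{13}-2\alpha_1-6\beta_{12}),\\
280(X+Y/7)&=133\gamma_{21}+\beta_{21}+70\beta_{23}-13\beta_{12}+3\alpha_1\\
&\qquad-11\beta_{13}+31\gamma_{31}+7\beta_{31}+10\beta_{32},\\
200(Y+k_{a_3}/20)&=\textstyle\sum'(7\beta_{31}+\alpha_3+27\gamma_{31}+31\beta_{13}-30\beta_{12}).
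\end{align*}
Therefore
\[|x_{c_{12}}-x_{b_{12}}|\leq0.8,\quad|X|\leq0.95,\quad|Y|\leq1.15,\quad|X+Y/7|\leq\tfrac{279}{280},\quad|Y|\leq0.96+|k_{a_3}|/20.\]
The term $\tau_3k_{a_3}k_{d_3}$ moves $x_{d_3}$ by $\tau_3k_{a_3}$ and moves nothing else. If $|Y|\leq0.99$, take $\tau_3=0$. Otherwise move $x_{d_3}$ towards $x_s$ by $|Y|-0.99$. The last inequality allows this with $|\tau_3|\leq1/20$. It replaces $X$ by $X+\lambda Y$ with $0\leq\lambda\leq1-0.99/1.15<1/7$, and $|X+\lambda Y|<1$ by convexity. The other edges are symmetric.
\end{proof}

\subsection{Making all inequalities strict}
Number the vertices of a face $F$ by $\mathbb Z/5$. Let $\chi$ be a smooth radial cutoff, compactly supported away from $0$ and equal to $1$ for $1\leq|k|\leq2$. For $\varepsilon>0$ small put
\[\Phi_F=\Phi^0|_{H_F}+\varepsilon\chi(k)\sum_i(k_{i-1}k_{i+1})^3(k_{i+2}-k_{i-2})(k_{i+1}-k_{i-1}).\]
This is even, has dihedral symmetry, and equals $\Phi^0$ on each corner. For $k$ supported on the corner at $0$, the point $x=\nabla\Phi_F(k)$ satisfies $x_{\pm1}-x_0=k_{\pm1}$, $x_{\pm2}-x_{\pm1}=k_{\mp1}/2+O(\varepsilon)$, and
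\begin{equation}\label{nudge}
x_2-x_{-2}=\tfrac12(k_1-k_{-1})\big(1+4\varepsilon\chi(k)(k_1k_{-1})^3\big).
\end{equation}
If $|k_{\pm1}|\leq1$, then $x$ varies by less than $1$ along the three other edges.

Let $I_F$ be the Legendre transform of $\Phi_F$. For an edge $e=uw$ let $I_e=(x_u-x_w)^2/2$. In a tile, let $\Phi_v$ be the Legendre transform of $\sum_{F\ni v}I_F-\sum_{e\ni v}I_e$. It is defined on $H_{U_v}$. The difference $\Phi_v-\Phi^0$ vanishes near $0$ and is $O(\varepsilon)$ in the $C^2$ norm. The $\Phi_v$ agree on intersections, by \eqref{cons} with minima in place of integrals. An \emph{extension} is a smooth function on $H_T$, with Hessian bounded above and below by positive constants, which restricts to every $\Phi_v$.

There is an extension $\Phi^0+P$ with $P=O(\varepsilon)$ in $C^2$. To see this, let $r$ be the function on $\bigcup_vH_{U_v}$ given by the $\Phi_v-\Phi^0$. For a vertex $p$ and $B\not\ni p$, let $k^B\in H_{B\cup p}$ agree with $k$ on $B$. Put
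\[P_p(k)=\sum_A\sum_{B\subset A}(-1)^{|A\setminus B|}r(k^B),\]
where $A\not\ni p$ runs over the sets such that $A\cup p$ lies in some $U_v$. Then $P_p=r$ on $H_{U_v}$ whenever $p\in U_v$. Take $P=\sum\zeta_pP_p$. Here the $\zeta_p$ are smooth with bounded derivatives, $\zeta_p$ vanishes where $k_p=0$, and $\sum\zeta_p=1$ outside a ball on which $r=0$.

Let $\mathcal L_v$ be the compact set of $k\in H_{U_v}$ such that $\nabla\Phi_v(k)$ is $1$-Lipschitz.

\begin{lemma}\label{strict}
Let $\varepsilon$ be small and $k\in\bigcup_v\mathcal L_v$. There is an extension $\Phi$ such that, for every $v$ with $k\in H_{U_v}$, the function $\nabla\Phi(k)$ varies by less than $1$ along all edges not in $U_v$.
\end{lemma}

\begin{proof}
We first treat a single $v$ with $k\in\mathcal L_v$. By compactness, it suffices to treat all such $k$ in a neighbourhood, independent of $\varepsilon$, of a point $k^0$ as in Lemma~\ref{gauss}. Start from $\Phi^0+\sum\tau_ik_{a_i}k_{d_i}+P$. This is an extension, because the product of two antipodal coordinates vanishes on every $H_{U_w}$.

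Only the edges \eqref{marginal} which are tight at $k^0$ need attention. Say that $x_{c_{12}}-x_{c_{13}}=1$ there. It is enough to make
\[\ell(x)=x_{c_{12}}-x_{c_{13}}-\tfrac12(x_{b_{12}}-x_{b_{13}})\]
negative on the gradient. On $H_{U_v}$ only $P$ contributes to $\ell$, and it contributes $O(\varepsilon)$.

If $k^0_{b_{32}}\neq0$, add $\lambda\varepsilon k_{b_{32}}k_{c_{12}}$ with $|\lambda|$ large and the appropriate sign. This moves only $x_{c_{12}}$, by $O(\varepsilon)$, and makes $\ell$ negative near $k^0$. The case $k^0_{b_{23}}\neq0$ is symmetric. Otherwise $k^0\in H_{U_{a_1}}$. On the face $a_1b_{12}c_{12}c_{13}b_{13}$, the gradient at $k^0$ then minimizes $I_F$ given the corner at $a_1$. By \eqref{nudge}, $\ell=-4\varepsilon+O(\varepsilon^2)$ at $k^0$. As $P=O(\varepsilon)$ in $C^2$, $\ell$ stays negative on a fixed neighbourhood.

We now have $\Phi$ for $v$, and $\nabla\Phi(k)$ is $1$-Lipschitz on $T$. If $k$ also lies in $H_{U_w}$, then $k\in\mathcal L_w$. The restriction of $\nabla\Phi(k)$ to $U_v$ is the same for all extensions. Using the one found for $w$, we see that the inequality is also strict on the edges of $U_v$ not in $U_w$.
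\end{proof}

\subsection{Proof of Proposition~\ref{scalar}}
Fix $\varepsilon$. For $\Phi$ on $H_A$ with Legendre transform $I$, and $b$ bounded and continuous, put
\[g[\Phi,b]=(2\pi\hbar)^{-(|A|-1)/2}\,b(\nabla I)\,\det(\nabla^2I)^{1/2}\,e^{-I/\hbar}.\]
By Laplace's method, its marginal on $B$ is $g[\Phi|_{H_B},b|_{H_B}+o(1)]$ as $\hbar\to0$, locally uniformly.

Let $q_e$ be the Gaussian of variance $\hbar$, restricted to $\Omega_e$ and normalized. The weight $m=g[\Phi_F,1]$ satisfies (H1) and (H2) for the corners. So the corner marginals of $m\mathbf 1_{\Omega_F}$ are $(1+o(1))q_eq_{e'}$. Lemma~\ref{weighted} corrects the error and gives $q_F=(1+o(1))m\mathbf 1_{\Omega_F}$ satisfying (P1). Average it over the symmetries of $F$.

Define $b_v$ by
\[\prod_{F\ni v}g[\Phi_F,1]\Big/\prod_{e\ni v}g[\Phi^0|_{H_e},1]=g[\Phi_v,b_v].\]
The $b_v$ are continuous, independent of $\hbar$, and bounded above and below by positive constants. They agree on intersections, since \eqref{cons} holds asymptotically. Extend them to a function $b$ on $H_T$ with the same properties.

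Cover $\bigcup\mathcal L_v$ by finitely many small balls. We require that the closure of each ball meets only those $H_{U_v}$ which contain its centre, and that the inequalities of Lemma~\ref{strict} persist on it for one extension $\Phi_j$. Complete this to an open cover of $H_T$ by the complement of $\bigcup\mathcal L_v$, with the extension $\Phi^0+P$. Take a subordinate partition of unity $(\chi_j)$, and let $m$ be the even part of $\sum_jg[\Phi_j,\chi_jb]$.

This weight satisfies (H1) and (H2) for the sets $U_v$. The marginals of $m\mathbf 1_{\Omega_T}$ are $1+o(1)$ times those prescribed by (P2). The same holds for $(m+\eta_0)\mathbf 1_{\Omega_T}$, if the constant $\eta_0>0$ is small enough in terms of $\hbar$. Lemma~\ref{weighted} corrects the error by a term $o(1)m$. For a fixed small $\hbar$, the result $q_T$ is at least $\eta_0$ on $\Omega_T$. Continuity follows from tameness with respect to the half-spaces defining $\Omega_T$. Transport $q_T$ by $W$.\qed

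\section{Pickard families on $\Gamma\backslash G$}

\subsection{Linear models}
To deform a family which is invariant under translations, we first express it as an average of compactly supported ones. From now on, tameness refers to the half-spaces of the edge constraints and to all half-spaces involving the variable of a single vertex. The constant $L\geq20$ is fixed in Lemma~\ref{anchor}.

\begin{definition}
Let $M_u\in\SL(n,\R)$ be given for each vertex. A \emph{linear model} for $(M_u)$ consists of the following data.
\begin{enumerate}
\item For each edge $e=uw$, a constraint $\|f\|_e$ which is a polyhedral norm of $f_w-M_wM_u^{-1}f_u$. If $\|f\|_e\leq1$ and one of $f_u,f_w$ has sup norm at most $L$, we require $|f_u-f_w|_\infty\leq2$. With the further constraints $|f_u|_\infty/L$, each $\cK(c)$ has the extension property.
\item A Pickard family $(q_c)$ with $Y_u=\R^n$, bounded below by a positive constant on the set where all $\|f\|_e<1$, and zero elsewhere.
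\item Tame functions $\tilde q_c$, supported where all the constraints are less than $1$, such that $\tilde q_c$ has marginal $\tilde q_{c'}$ on $c'\subset c$, and
\[q_c(f)=\int_{\R^n}\tilde q_c\big((f_u-M_uh)_u\big)\,dh.\]
\end{enumerate}
\end{definition}

A product of linear models is a linear model. Multiplying all $M_u$ on the right by one element of $\SL(n,\R)$ changes nothing. So on a given cell we normalize one of them to be the identity.

\begin{lemma}\label{anchor}
For $L$ large, the family of Proposition~\ref{scalar} is part of a $W$-invariant linear model with $n=1$.
\end{lemma}

\begin{proof}
Condition (1) follows from Lemma~\ref{graph}. We construct bounded functions $Q_c$ on $\Omega_c$, compatible with marginals, equal to $0$ where the coordinates are very negative and to $q_c$ where they are very positive. For a vertex take $\mathbf 1[x>0]$.

Suppose that they are given on the boundary of $c$, and pick $p\in c$. They differ from the marginals of $q_c\mathbf 1[x_p>0]$ by compactly supported tame functions. These differences are consistent. For an edge, both have integral zero, because $q_c$ is even. In the other cases the integrals agree because the boundary is connected. Corollary~\ref{crude}, applied in a large box, gives $Q_c$. Average it over the symmetries of $c$. Finally put $\tilde q_c(x)=Q_c(x+(1,\dots,1))-Q_c(x)$.
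\end{proof}

In all our models, the function $\tilde q_u$ of a vertex is the indicator of $(-1,0]^n$.

\subsection{Deforming a model}
Fix a linear model on a cell $c$ and its boundary. We consider two kinds of \emph{$\varepsilon$-deformation}.
\begin{itemize}
\item[(L)] Matrices $M'_u\in\SL(n,\R)$ within $\varepsilon$ of $M_u$. Put $G=\Gamma=Y_u=\R^n$, where $h\in G$ acts on $Y_u$ by adding $M'_uh$. Write $y_u=M'_uh+f_u$. The \emph{atoms} are the points.
\item[(N)] Here $G$ is a fixed connected Lie group with Lie algebra $\R^n$, $\Gamma$ is a fixed uniform lattice, and $Y_u=G$. We are given $\varphi_1(u)\in G$ with $\Ad\varphi_1(u)^{-1}$ within $\varepsilon$ of $M_u$, and $0<\sigma\leq\varepsilon$. Write $y_u=h\varphi_1(u)\exp(\sigma f_u)$. We are also given a partition of $G$ into Borel \emph{atoms} of positive measure and of diameter at most $\varepsilon\sigma$ for a fixed left-invariant metric. They are permuted freely by $\Gamma$, with finitely many orbits. The Haar measure is scaled to be $df$ at the identity in the chart $\exp(\sigma f)$.
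\end{itemize}
In both cases, each $h\in G$ gives coordinates $f$ on a region of $\prod Y_u$. On bounded sets of coordinates, changing $h$ changes $f$ by a translation $(M_uh')_u$, up to an error which tends to $0$ in $C^1$ with $\varepsilon$.

Fix a small $t>0$. For an oriented edge $e=uw$, call $(y_u,y_w)$ \emph{allowed} if the two atoms contain points which, for some $h$, have coordinates $(0,f_w)$ with $\|(0,f_w)\|_e<1-t/2$. This condition is $\Gamma$-invariant. For $\varepsilon$ small in terms of $t$, it satisfies \eqref{sandwich} in the box $|f|_\infty<L$, for every $h$.

An \emph{anchored family} consists of bounded functions $\tilde p_c(h,f)$, invariant under $h\mapsto\gamma h$ for $\gamma\in\Gamma$, supported on allowed points of the box, compatible with marginals in $f$, and equal to $\tilde q_u$ at vertices. It defines functions $p_c$ as follows. Push $\tilde p_c\,dh\,df$ forward to $\prod Y_u$, take the density, and average over products of atoms. The $p_c$ are $\Gamma$-invariant and compatible with marginals. Since $G$ is unimodular, $p_u=1$. We call the anchored family \emph{Pickard} if $(p_c)$ is. We call it \emph{$\alpha$-close} if $|\tilde p_c-\tilde q_c|\leq\alpha$ on allowed points.

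Since $\tilde q_c$ is tame, its integral over $h$ is stable under the small distortions above. So for an $\alpha$-close family,
\begin{equation}\label{close}
p_c=q_c+O(\alpha)+o(1)\quad\text{uniformly on allowed points, as }\varepsilon\to0.
\end{equation}

\begin{proposition}\label{deform}
For every $\alpha>0$ there is $\alpha'>0$ with the following property. If $t\leq\alpha'$ and $\varepsilon$ is small in terms of $t$, every $\alpha'$-close anchored Pickard family on the boundary of $c$ extends to an $\alpha$-close anchored Pickard family on $c$. In case (L), tame data give a linear model for $(M'_u)$.
\end{proposition}

\begin{proof}
Restrict $\tilde q_c$ to the allowed points. Above an allowed point of a boundary cell, this removes a set of volume $O(t)$. So the marginals differ from the given functions by $O(\alpha')$. Correct this with Corollary~\ref{crude}, separately for each $h$. We get an anchored family on $c$.

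Next go through the members $K\in\cK(c)$ not contained in a boundary cell, in order of size. Let $p_K$ be the marginal prescribed by (P1), (P2) and \eqref{cons}. Let $\delta$ be $p_K$ minus the current marginal of $p_c$. It is $\Gamma$-invariant, constant on products of atoms, and supported on allowed points. It is small by \eqref{close}, because $q$ is Pickard. Its marginals on the smaller members vanish.

Take $p\in K$ as in Lemma~\ref{graph}(2). For each $h$ define $\tilde\delta$ by
\[\tilde\delta(h,f)\,df=\tilde q_p(f_p)\,df_p\cdot\delta(y)\prod_{u\in K\setminus p}dy_u.\]
It is small and supported in the box, and $\tilde\delta\,dh\,df$ pushes forward to $\delta$. Its marginals vanish on the smaller members containing $p$, hence on all smaller members. So $\tilde\delta$, together with the zero function on each member not containing $K$, is a consistent family. Add to $\tilde p_c$ the function given by Corollary~\ref{crude}. This corrects $K$, and changes neither the boundary cells nor the members already treated.

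After a bounded number of steps, (P1) or (P2) holds. All corrections are small, so $p_c$ is bounded below on allowed points by \eqref{close}. In case (L) the corrections are tame and independent of $h$, and condition (1) is stable under perturbation.
\end{proof}

\subsection{Proof of Theorem~\ref{D}}

\begin{definition}\label{small}
A framed representation is \emph{$\theta$-small} if the Lie algebra $\g$ has a basis and, for each cell $c$, a partition of this basis into blocks of size at most $256$, with the following properties. The partitions are $\Delta$-invariant, and the partition of $c'\subset c$ refines that of $c$. For $u,w\in c$, the matrix $\Ad(\varphi(w)^{-1}\varphi(u))$ is block diagonal, each block has determinant $1$, and its entries are within $\theta$ of those of the identity.
\end{definition}

\begin{proof}[Proof of Theorem~\ref{D}]
The group $\Delta$ acts freely on the cells. So we can orient the edges and make all choices on one cell of each orbit. Put $M_u=\Ad\varphi(u)^{-1}$.

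We first construct a $\Delta$-invariant linear model for $(M_u)$, on edges, then faces, then tiles. On a cell $c$ it will be a product over the blocks of $c$. For one block, the normalized matrices $M_u$ are a deformation of kind (L) of a power of the model of Lemma~\ref{anchor}. The data already chosen on the boundary split along the blocks of $c$, and each factor is a product of at most $256$ earlier solutions. So Proposition~\ref{deform} applies block by block. Choose its constants for tiles, then for faces, then for edges, then choose $t$, and finally $\theta_0$. Only the first $256$ powers of one model are involved. Hence $\theta_0$ is absolute.

Now keep this model on $\g$ fixed. Let $(\Delta_1,\rho_1,\varphi_1)$ be close enough to $(\Delta,\rho,\varphi)$. We may assume that $\Delta_1<\Delta$. For all small $\sigma$ and small atoms, $\varphi_1$ defines a deformation of kind (N) on each cell, after normalization. Apply Proposition~\ref{deform} to edges, faces and tiles again. Transport the solutions by
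\[\tilde p_{\gamma c}(h\rho_1(\gamma)^{-1},\cdot)=\tilde p_c(h,\cdot),\qquad\gamma\in\Delta_1.\]
The resulting family $(p_c)$ is invariant under $\Gamma$ and $\Delta_1$, and is constant on products of atoms. So it satisfies the hypotheses of Theorem~\ref{periodic}, with $Y$ the set of atoms.

We get $\Delta'$, $\rho':\Delta'\to\Gamma$ and an equivariant map from vertices to atoms. Choosing a point in each atom $\Gamma$-equivariantly gives $\varphi'$. Every edge is allowed, so the increments of $\varphi'$ are within $O(\sigma)$ of those of $\varphi_1$. Take $\sigma$ small.
\end{proof}

\section{Construction of Zariski-dense $3$-manifold groups}

\subsection{Folding hyperbolic space}
Let $n_1,\dots,n_{12}\in\R^{3,1}$ be the unit normals to the faces of a base tile $T_0$, and $x_0$ its centre. Let $\Delta$ be a finite index subgroup of $[W,W]$. It is torsion-free and preserves a coorientation of the walls. Let $V=\R^{N,1}$ be the orthogonal sum of $\R^{3,1}$ and of one line $\R e_\kappa$, with $\langle e_\kappa,e_\kappa\rangle=1$, for each $\Delta$-orbit $\kappa$ of walls. Fix $\theta\in(0,\pi/2)$. If $\kappa$ has colour $s$, let $R_\kappa$ be the rotation by $\theta$ in the plane spanned by $n_s$ and $e_\kappa$.

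Put $\varphi(T_0)=1$. Put $\varphi(T')=\varphi(T)R_\kappa^{\pm1}$ when one passes from $T$ to $T'$ across a wall of $\kappa$, the sign being given by the coorientation. Crossing walls give orthogonal planes, hence commuting rotations. So $\varphi$ is well defined, and it is equivariant under a homomorphism $\rho:\Delta\to\SO^0(N,1)$. For each vertex $u$, choose equivariantly a tile containing it, and give $\varphi(u)$ the value of that tile.

\begin{lemma}\label{fold}
For each $\theta$ one can choose $\Delta$ so that $u\mapsto\varphi(u)x_0$ is a quasi-isometric embedding into $\HH^N$.
\end{lemma}

\begin{proof}
Given $\ell$, use (F2) for the wall stabilizers to choose $\Delta$ such that minimal galleries of length at most $\ell$ cross walls in distinct orbits. Consider such a gallery, with colours $s_1,\dots,s_k$. The projection of $R_{\kappa_1}^{\pm1}\cdots R_{\kappa_k}^{\pm1}x_0$ to $\R^{3,1}$ is $P_{s_1}\cdots P_{s_k}x_0$, where $P_sx=x-(1-\cos\theta)\langle x,n_s\rangle n_s$. We have
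\[-\langle P_sx,P_sx\rangle=-\langle x,x\rangle+\sin^2\theta\,\langle x,n_s\rangle^2.\]
Among four consecutive letters of a reduced word, two correspond to disjoint walls of $T_0$. If the four steps multiplied the Lorentz norm by a factor close to $1$, the point of $\HH^3$ would barely move and would be close to both walls. So this factor is at least some $\lambda=\lambda(\theta)>1$.

Hence the images of the ends of the gallery are at a distance $d$ with $\cosh d\geq\lambda^{\lfloor k/4\rfloor}$. Each step has bounded length. Minimal galleries are thus sent to $\ell$-local quasi-geodesics, with constants independent of $\ell$ and $N$. The hyperbolicity constant of $\HH^N$ does not depend on $N$. For $\ell$ large, the local-to-global principle concludes.
\end{proof}

From now on $G$ is a connected classical simple group containing $\SO^0(N,1)$, in such a way that its defining real representation $E$ restricts to $V^a$ plus a trivial representation, with $a\geq1$.

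\begin{lemma}\label{stable}
If $(\Delta',\rho',\varphi')$ is close enough to $(\Delta,\rho,\varphi)$, then $\rho'$ is Anosov and faithful.
\end{lemma}

\begin{proof}
Let $\sigma_i$ denote singular values on $\bigwedge^aE$, for a suitable Euclidean structure. If $g\in\SO^0(N,1)$ moves $x_0$ by $d$, then $\sigma_1(g)=e^{ad}$ and $\sigma_2(g)/\sigma_1(g)=e^{-d}$. Cut a geodesic edge path into segments of length $m$, and let $g_i$ be the product of the increments along the $i$-th one. By Lemma~\ref{fold} and the Morse lemma,
\[\sigma_1(g_ig_{i+1})>\epsilon\,\sigma_1(g_i)\sigma_1(g_{i+1}),\qquad\sigma_2(g_i)/\sigma_1(g_i)<\kappa_m,\]
where $\epsilon>0$ does not depend on $m$ and $\kappa_m\to0$. The avalanche principle \cite[Chapter 2]{DK} says that, when $\kappa_m/\epsilon^2$ is small, these inequalities force $(\sigma_1/\sigma_2)(g_1\cdots g_k)$ to grow exponentially in $k$. Fix such an $m$. The inequalities involve finitely many matrices, so they persist for $\varphi'$. Thus $(\sigma_1/\sigma_2)(\rho'(\gamma))$ grows exponentially with the length of $\gamma$. This is the Anosov property \cite{BPS}. The kernel is finite, hence trivial.
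\end{proof}

\subsection{Bending}
Since $\g\subset E\otimes E^*$, the $\SO^0(N,1)$-module $\g$ is a sum of copies of
\begin{equation}\label{modules}
\R,\qquad V,\qquad\textstyle\bigwedge^2V,\qquad\operatorname{Sym}^2_0V.
\end{equation}

\begin{lemma}\label{bend}
There are framed representations $(\Delta_1,\rho_1,\varphi_1)$ arbitrarily close to $(\Delta,\rho,\varphi)$ such that $\rho_1(\Delta_1)$ is Zariski-dense in $G$.
\end{lemma}

\begin{proof}
Let $\Sigma$ be a wall of colour $s$ and orbit $\kappa$, and $T$ an adjacent tile. The plane $\Pi_\Sigma=\varphi(T)\langle n_s,e_\kappa\rangle$ does not depend on $T$, and $\rho$ sends the stabilizer of $\Sigma$ into $\SO^0(\Pi_\Sigma^\perp)$. Let $Z_\Sigma$ be the identity component of the centralizer in $G$ of the latter group.

The $Z_\Sigma$ generate $G$. Indeed, the group they generate contains the rotations of each $\Pi_\Sigma$, hence each $\varphi(T)$, hence the rotations of each plane $\langle n_s,e_\kappa\rangle$. The $n_s$ span $\R^{3,1}$ and their non-orthogonality graph is connected, so these rotations generate $\SO^0(N,1)$. The Lie algebra of the group is therefore a submodule of $\g$ containing all vectors fixed by $\SO^0(N-2,1)$. Each module in \eqref{modules} has such a non-zero vector, so this Lie algebra is $\g$. Choose $X_i\in\operatorname{Lie}Z_{\Sigma_i}$, $1\leq i\leq m$, generating $\g$.

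Let $H$ be the identity component of the Zariski closure of $\rho(\Delta)$, and $\Delta_0=\rho^{-1}(H)$. Finitely generated linear torsion groups are finite. So $H$ is generated by the identity components of the closures of finitely many cyclic subgroups of $\rho(\Delta)$. Taking high powers gives a classical Schottky group $F_0<\Delta_0$ whose image is Zariski-dense in $H$. We may assume that $T_0$ lies inside its standard fundamental polyhedron.

Translate each pair $(\Sigma_i,X_i)$ by an element of $\Delta_0$, so that the $\Sigma_i$ bound disjoint half-spaces inside this polyhedron, away from $T_0$. Then $\operatorname{Lie}H$ and the $X_i$ still generate $\g$. Add Schottky generators $\gamma_i\in\Delta_0$, with attracting half-space behind $\Sigma_i$ and repelling half-space behind none of the $\Sigma_j$.

Combine this Schottky group with deep finite index subgroups of the stabilizers of the $\Sigma_i$. By Klein's combination theorem the result is convex cocompact, and the $\Sigma_i$ give disjoint embedded closed surfaces in its quotient. By (F2), a compact set containing these surfaces and the loops of the Schottky generators embeds in a finite cover $\Delta_1\backslash\HH^3$. There, the loops of $F_0$ miss the surfaces, and the loop of $\gamma_i$ crosses only the $i$-th surface, once.

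Bend $\rho|_{\Delta_1}$ along these surfaces by $z_i=\exp(tX_i)$, as in Johnson--Millson \cite{JM}. On the frames this multiplies $\varphi(T)$ on the left by the conjugates of the $z_i^{\pm1}$ attached to the lifts which separate $T_0$ from $T$. By cocompactness, the increments converge uniformly as $t\to0$. The new representation equals $\rho$ on $F_0$ and sends $\gamma_i$ to $z_i\rho(\gamma_i)$. So its Zariski closure contains $H$ and the $z_i$. For all but countably many $t$ it contains the groups $\exp(\R X_i)$, and hence $G$.
\end{proof}

\subsection{Proof of Theorem~\ref{A}}
We first fix $\theta$. Replace $G$ temporarily by its product with a compact torus of dimension $\dim G$, in which $\Gamma$ is still a uniform lattice. By \eqref{modules}, the Lie algebra becomes a sum of copies of $\R$, $V$, $\bigwedge^2V$ and $\operatorname{Sym}^2V$. Take the basis of monomials in a fixed basis of $\R^{3,1}$ and the $e_\kappa$.

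For a cell $c$, let $V_c$ be spanned by $\R^{3,1}$ and the $e_\kappa$ of the walls meeting $c$. Its dimension is at most $16$. For $u,w\in c$, the element $\varphi(w)^{-1}\varphi(u)$ is a product of at most six rotations $R_\kappa^{\pm1}\in\SO^0(V_c)$. In each summand, group the monomials according to their factors outside $V_c$. The blocks have size at most $256$ and span $\SO^0(V_c)$-modules. Hence $(\Delta,\rho,\varphi)$ is $C\theta$-small, with $C$ absolute. Fix $\theta\leq\theta_0/C$. Lemma~\ref{fold} then fixes $\Delta$ and $N$.

By the classification, a non-compact simple Lie algebra of large enough dimension is classical and contains $\mathfrak{so}(N,1)$ in the required way. This is clear for the linear algebras, for $\mathfrak{so}(n,\mathbb C)$, and for $\mathfrak{so}(p,q)$, $\mathfrak{su}(p,q)$ and $\mathfrak{sp}(p,q)$. The real and complex symplectic algebras of rank $n$ contain $\mathfrak{gl}(n,\R)$, and $\mathfrak{so}^*(2n)$ contains $\mathfrak u(n-1,1)$. This defines $n_0$. By Selberg's lemma the statement is unchanged by isogenies of linear groups, so we may take $G$ classical.

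Take $(\Delta_1,\rho_1,\varphi_1)$ from Lemma~\ref{bend}, close enough for Theorem~\ref{D} and Lemma~\ref{stable}. Apply Theorem~\ref{D} and forget the torus. We get framed representations $(\Delta'_k,\rho'_k,\varphi'_k)$ into $\Gamma$ whose increments converge uniformly to those of $\varphi_1$. We may assume that $\Delta'_k<\Delta_1$. For $k$ large, $\rho'_k$ is faithful and Anosov. Its image is the fundamental group of the closed hyperbolic manifold $\Delta'_k\backslash\HH^3$. It has infinite index, since the virtual cohomological dimension of $\Gamma$ is larger than $3$.

It remains to show that the image is Zariski-dense for $k$ large. Otherwise, along a subsequence, the Lie algebras $\mathfrak l_k$ of the Zariski closures have a fixed dimension $d$, with $0<d<\dim\g$. Fix a vertex $u$. Let $m_k$ be the distribution of
\[\Ad\varphi'_k(\gamma u)^{-1}\,\mathfrak l_k\]
on the Grassmannian of $d$-planes of $\g$, for $\gamma$ uniform in the finite set $\Delta'_k\backslash\Delta_1$. For each $g\in\Delta_1$, the elements $\varphi'_k(\gamma u)^{-1}\varphi'_k(\gamma gu)$ converge to $\varphi_1(u)^{-1}\rho_1(g)\varphi_1(u)$, uniformly in $\gamma$. So any weak limit of the $m_k$ is invariant under a conjugate of $\rho_1(\Delta_1)$, which is unbounded and Zariski-dense.

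By Furstenberg's lemma \cite[\S3.2]{Zi}, the stabilizer of a probability on the Grassmannian is compact modulo the subgroup which fixes its support pointwise. This subgroup is therefore unbounded. It is algebraic and normalized by a Zariski-dense group, so it is all of $G$. The support then consists of $d$-dimensional ideals of the simple algebra $\g$, a contradiction.\qed

\end{document}
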